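\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ze}{\zeta}

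\begin{document}
\title{\textbf{Real algebraic cycles and the volume spectrum}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\alpha$ be a non-zero mod $2$ cohomology class of the space of relative mod $2$ $k$-cycles in the unit $n$-ball, and let $\V(\alpha)$ be its min-max volume. We show that $\alpha$ is detected by a family of real algebraic $k$-cycles of degree at most $C(n)\V(\alpha)$. This answers a question of Guth. We also give a formula, accurate up to a dimensional constant, for the least degree in which $\alpha$ can be detected.
\end{abstract}

\section{Introduction}

The eigenvalues $0=\mu_0<\mu_1\leq\dots$ of the Laplacian on a closed, connected Riemannian manifold are min-max values: $\mu_p$ is obtained by maximizing the Rayleigh quotient over a $(p+1)$-dimensional space of functions and then minimizing over the space. On the round sphere $S^n$ the optimal spaces consist of polynomials. If $d$ is the least degree for which the polynomials of degree at most $d$ restrict to a space of dimension greater than $p$, then $\mu_p=d(d+n-1)$. Thus $\sqrt{\mu_p}$ is comparable to an algebraic degree. This article concerns a non-linear form of this fact.

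Gromov \cite{Gro88,Gro03} proposed to replace functions by cycles and the Rayleigh quotient by volume. Fix $1\leq k\leq n-1$, put $m=n-k$, and let $\cZ$ be the space of relative mod $2$ flat $k$-cycles in the closed unit ball $B\subset\R^n$. By Almgren's theorem \cite{Alm62,GL25}, $\cZ$ has the weak homotopy type of $K(\Z_2,m)$. Let $\la\in H^m(\cZ;\Z_2)$ be the fundamental class. A \emph{family} is a continuous map $F$ from a finite simplicial complex to $\cZ$, and it \emph{detects} a class $\alpha\in H^*(\cZ;\Z_2)$ if $F^*\alpha\neq0$. The min-max volume of $\alpha\neq 0$ is
\[
\V(\alpha)=\inf\Big\{\sup_x\bM(F(x)):F\text{ detects }\alpha\Big\}.
\]
The numbers $\omega_p=\V(\la^p)$ form the volume spectrum. Gromov \cite{Gro03} and Guth \cite{Gut09} showed that $\omega_p$ is comparable to $p^{m/n}$. Liokumovich, Marques and Neves \cite{LMN18} proved the Weyl law for Euclidean domains, and for Riemannian manifolds in codimension one. It was extended to manifolds in higher codimension by Guth and Liokumovich \cite{GL25}, Staffa \cite{Sta24} and Wu \cite{Wu26}. These asymptotics play a central part in the construction of infinitely many minimal hypersurfaces \cite{MN17,IMN18,Son23}.

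When $m\geq2$ there are many classes other than cup powers. For a class $\xi$ of degree $p$, write $\Sq_i\xi=\Sq^{p-i}\xi$. A \emph{tower} is a tuple $I=(q_0,\dots,q_{m-1})$ of non-negative integers. We set
\[
\la_I=\Sq_0^{q_0}\cdots\Sq_{m-1}^{q_{m-1}}\la,\qquad w(I)=\prod_{j=0}^{m-1}2^{\,q_j\frac{m-j}{n-j}},
\]
where the exponents on the $\Sq_j$ denote iteration. Guth \cite{Gut09} proved that
\begin{equation}\label{e.guth}
c(n,\ve)\,w(I)^{1-\ve}\leq\V(\la_I)\leq C(n)\,w(I)\qquad\text{for every }\ve>0.
\end{equation}
For a finite set $S$ of towers, let $\la_S=\prod_{I\in S}\la_I$ and $w(S)=\sum_{I\in S}w(I)$. By Serre's theorem \cite{Ser53}, the classes $\la_S$ form a basis of $H^*(\cZ;\Z_2)$. For $\alpha\neq0$, we define $w(\alpha)$ to be the least value of $w(S)$ among the $\la_S$ which occur in $\alpha$.

In codimension one, the zero sets of polynomials of degree $d$ have volume at most $C(n)d$ and detect $\la^p$ for $p\leq\binom{n+d}{n}-1$. They therefore give the correct order of $\omega_p$. On the round $2$-sphere they are exactly optimal, by a theorem of Chodosh and Mantoulidis \cite{CM23}. In higher codimension, Guth's upper bounds come from piecewise linear families. He observed that, by work of Lawson \cite{Law89} and Lam \cite{Lam90}, each $\la_I$ is also detected by real algebraic cycles of some degree. Let $\D(\alpha)$ be the least $d$ such that $\alpha$ is detected by a family of real algebraic $k$-cycles of degree at most $d$ (see Section \ref{s.alg}). Since volume is bounded by degree, $\V(\alpha)\leq C(n)\D(\alpha)$. At the end of the introduction of \cite{Gut09}, Guth asked for the size of $\D(\alpha)$, and whether
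\begin{equation}\label{e.question}
\D(\alpha)\leq C(k,n)\,\V(\alpha).
\end{equation}
His results give \eqref{e.question} in a few cases, including codimension one. We know of no later progress, even for $\alpha=\la^p$ with $m\geq2$.

We prove \eqref{e.question} for all $k$, $n$ and $\alpha$. The first theorem constructs the algebraic families.

\begin{thm}\label{thm1}
Let $\alpha\in H^*(\cZ;\Z_2)$ be a non-zero class of positive degree. Then
\[
\D(\alpha)\leq C(n)\,w(\alpha).
\]
The family which detects $\alpha$ can be parametrized by the real points of a smooth projective variety, and its general member is a sum of smooth complete intersections.
\end{thm}

The second theorem says that no family of flat cycles does better by more than a constant factor.

\begin{thm}\label{thm2}
For every non-zero class $\alpha\in H^*(\cZ;\Z_2)$ of positive degree,
\[
c(n)\,\V(\alpha)\leq\D(\alpha)\leq C(n)\,\V(\alpha),
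\]
and $\D(\alpha)$ is comparable to $w(\alpha)$. In particular, $\D(\la^p)$ is comparable to $p^{(n-k)/n}$.
\end{thm}

As a consequence we find the range of dimensions in which algebraic cycles of bounded degree carry all the homology of $\cZ$. Let $\cC_{\leq d}$ be the space of real algebraic $k$-cycles of degree at most $d$.

\begin{cor}\label{cor}
For $d\geq1$, the map $H_p(\cC_{\leq d};\Z_2)\to H_p(\cZ;\Z_2)$ is onto for all $p\leq c(n)\,d^{\frac{n}{n-k}}$. It fails to be onto for some $p\leq C(n)\,d^{\frac{n}{n-k}}$.
\end{cor}

The constants in these statements are not optimal, and we do not claim that algebraic families attain $\V(\alpha)$ exactly.

One step of our argument resembles Dey's proof \cite{Dey20} of the inequality $\omega_{p+q+1}\leq\omega_p+\omega_q+W$ for hypersurfaces, where $W$ is the one-parameter width. He combines two sweepouts over the join of their parameter spaces, and a moving interface decides where each of them is visible. In our setting, moving interfaces cut a point of a multiple join into two points of shorter joins, and it follows that a Steenrod square nearly doubles the length of the joins on which a class vanishes (Lemma \ref{l.join}). Lemma \ref{l.depth} is the counterpart of this statement for semi-algebraic families.

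The families in Theorem \ref{thm1} are obtained by intersecting $m$ linear systems. For a tower $I$, the systems have the dimensions needed to detect $\la_I$ when the product of their degrees is about $w(I)$. The difficulty is that systems of this size contain improper intersections. We resolve these by blowing up, which changes the pull-back of $\la$ by an error term that we do not compute. Lemma \ref{l.depth} shows that the tower $I$ annihilates this error. For Theorem \ref{thm2} we also need a lower bound for $\V(\alpha)$ which has no $\ve$ and covers products and sums of towers. We deduce it from Lemma \ref{l.join} in Section \ref{s.vol}.

Several ingredients come from elsewhere. Both lemmas rest on Guth's Vanishing Lemma \cite{Gut09}. The effect of Steenrod squares on a skeletal filtration is classical for fibrations \cite{Ara57}, and our way of cutting an interval is the one behind Steenrod's cup-$i$ products \cite{Ste47} and the Hobby--Rice theorem \cite{HR65}. The count of polynomials on a variety is familiar from multilevel polynomial partitioning \cite{MP15}. Claim \ref{c.avoid} is an averaging argument in the manner of Federer and Fleming \cite{FF60} and Gromov \cite{Gro10}, and Claim \ref{c.step} uses the dyadic proof of Frostman's lemma.

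\section{Notation and Preliminaries}

Homology and cohomology have coefficients in $\Z_2$. The letters $c$ and $C$ denote positive constants which depend only on $n$ and may change from line to line. A class \emph{vanishes on} a subset if its restriction to that subset is zero. This can be tested on maps from finite complexes. If $\xi$ and $\xi'$ vanish on open sets $U$ and $U'$, then $\xi\xi'$ vanishes on $U\cup U'$.

\subsection{The space of cycles}\label{s.cycles}
We take $\cZ$, its flat norm $\cF$ and its mass $\bM\geq\cF$ as in \cite[Section 2]{LMN18}. It is a topological group under addition, and the sets $\{\bM\leq L\}$ are compact. The class $\la$ takes the value $1$ on the $m$-parameter family of parallel $k$-planes.

There is $\delta=\delta(n)>0$ such that
\begin{equation}\label{e.delta}
\la\text{ vanishes on }\{z\in\cZ:\cF(z)<\delta\}.
\end{equation}
Indeed, an $m$-dimensional finite complex is a retract of a cubical subcomplex of $[0,1]^{2m+1}$. On such a subcomplex, a family of sufficiently small flat norm is null-homotopic \cite[Proposition 2.12]{LMN18}.

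Let $\beta\subset B$ be a closed ball with center $y$ and radius $r$. For $z\in\cZ$, let $z_\beta\in\cZ$ be the restriction of $z$ to $\beta$, rescaled to unit size. It is the push-forward of $z$ by $x\mapsto(x-y)/r$ followed by the nearest point projection onto $B$. Hence $\bM(z_\beta)=r^{-k}\|z\|(\operatorname{int}\beta)$, and $(z,\beta)\mapsto z_\beta$ is continuous by the homotopy formula. The admissible pairs $(y,r)$ form a convex set and $z_B=z$. So if $F$ is a family and $\beta(x)$ varies continuously, then $x\mapsto F(x)_{\beta(x)}$ is homotopic to $F$.

\subsection{Steenrod squares}
For a tower $I$ and $0\leq j\leq m-1$, put
\[
N_j(I)=2^{q_0+\dots+q_j},\qquad \ell_j(I)=N_0(I)+\dots+N_j(I),
\]
and let $\ell_j(S)=\sum_{I\in S}\ell_j(I)$. The vector $\ell(I)=(\ell_0(I),\dots,\ell_{m-1}(I))$ determines $I$.

The operation $\Sq_i$ is additive, takes degree $s$ to degree $2s-i$, and is the identity in degree $i$. Applying $s\mapsto2s-i$ a total of $q$ times gives $i+2^q(s-i)$. It follows that
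\begin{equation}\label{e.rec}
\begin{gathered}
\text{if we start from $s=j+1$ and apply $s\mapsto2s-i$ exactly $q_i$ times,}\\
\text{for $i=j,j-1,\dots,0$ in turn, then we end at $\ell_j(I)$.}
\end{gathered}
\end{equation}
In particular $\deg\la_I=\ell_{m-1}(I)$.

The numbers $\frac{m-j}{n-j}=1-\frac{k}{n-j}$ are strictly decreasing in $j$. Summation by parts therefore gives $w(I)=\prod_jN_j(I)^{\gamma_j}$, with $\gamma_j>0$ and $\sum_j\gamma_j=m/n$. Summing geometric series, we get for any positive numbers $A_j$
\begin{equation}\label{e.geom}
\sum\big\{w(J):N_j(J)\leq A_j\text{ for all }j\big\}\leq C\prod_jA_j^{\gamma_j}.
\end{equation}

Addition in $\cZ$ induces the Pontryagin product on $H_*(\cZ)$. Since $\cZ$ is $(m-1)$-connected, $\la$ is primitive, and hence so is every $\la_I$. Thus, for $h_1,\dots,h_r\in H_*(\cZ)$,
\begin{equation}\label{e.pont}
\langle\la_T,h_1\cdots h_r\rangle=\sum_{T=T_1\sqcup\dots\sqcup T_r}\ \prod_{l=1}^r\langle\la_{T_l},h_l\rangle .
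\end{equation}
Let $\{\la_S^*\}$ be the basis of $H_*(\cZ)$ dual to $\{\la_S\}$. By \eqref{e.pont}, $\la_S^*=\prod_{I\in S}\la_{\{I\}}^*$.

\begin{lem}[{\cite[Vanishing Lemma]{Gut09}}]\label{l.guth}
Let $X$ be a simplicial complex, $\xi\in H^*(X)$, and $V\subset S^i\times X$ an open set on which the pull-back of $\xi$ vanishes. Then $\Sq_i\xi$ vanishes on
\[
\{x\in X:\text{for every }\theta\in S^i,\ (\theta,x)\in V\text{ or }(-\theta,x)\in V\}.
\]
\end{lem}

\subsection{Real algebraic cycles}\label{s.alg}
A \emph{real algebraic $k$-cycle} is an effective $k$-dimensional algebraic cycle $\ze=\sum n_VV$ in $\CP^n$ which is invariant under complex conjugation. We write $|\ze|$ for its support. The cycles of a given degree form the real points of a Chow variety, and we give them the classical topology. Addition of cycles is continuous, and so is intersection with a linear space at the cycles which meet that space properly. The support depends continuously on the cycle. If forms $P_0,\dots,P_j$ meet properly, then the Chow form of their intersection cycle is a resultant, and so is a polynomial in their coefficients. See \cite[Chapters 3, 4 and 13]{GKZ94}.

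If $V$ is irreducible and invariant under conjugation, its non-singular real points carry a mod $2$ cycle \cite{BH61}. Let $\rho(\ze)\in\cZ$ be the sum of these cycles over the invariant components of $\ze$, with coefficients $n_V$, restricted to $B\subset\R^n\subset\CP^n$. Then $\rho(\ze+\ze')=\rho(\ze)+\rho(\ze')$. Almost every real $m$-plane meets $|\ze|\cap\R^n$ in at most $\deg\ze$ points, so Crofton's formula gives
\begin{equation}\label{e.crofton}
\bM(\rho(\ze))\leq C\deg\ze .
\end{equation}

\begin{lem}\label{l.cont}
The map $\rho:\cC_{\leq d}\to\cZ$ is continuous.
\end{lem}
\begin{proof}
Let $\ze_i\to\ze$. By \eqref{e.crofton} and compactness, we may assume that $\rho(\ze_i)\to z$, and we must show that $z=\rho(\ze)$. Choose generic orthonormal coordinates on $\R^n$. Let $\pi:\R^n\to\R^k$ be a coordinate projection, and let $\Lambda_v\subset\CP^n$ be the complex linear space spanned by $\pi^{-1}(v)$. All the $\Lambda_v$ have the same part at infinity. By genericity, this part meets $|\ze|$ in a finite set, and it misses the components of $\ze$ which are not contained in the hyperplane at infinity. Hence each $\Lambda_v$ meets $\ze$ properly, and $\ze_i\cdot\Lambda_v\to\ze\cdot\Lambda_v$ as $0$-cycles.

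For almost every $v$, the slices of $\rho(\ze_i)$ and $\rho(\ze)$ at $v$ are the mod $2$ sums of the real points of these $0$-cycles in the open ball. Non-real points occur in conjugate pairs. So the slices of $\rho(\ze_i)$ converge to the slice of $\rho(\ze)$, locally in the flat norm. Along a subsequence they also converge to the slice of $z$, for almost every $v$. Thus almost all slices of the rectifiable chain $z-\rho(\ze)$ are zero, for every coordinate projection. By the area formula, $z=\rho(\ze)$.
\end{proof}

A \emph{family of real algebraic cycles} is a continuous map $\ze:X\to\cC_{\leq d}$. For $\alpha\in H^*(\cZ)$ we abbreviate $(\rho\circ\ze)^*\alpha$ to $\ze^*\alpha$, and we say that $\ze$ detects $\alpha$ if $\ze^*\alpha\neq0$. This completes the definition of $\D(\alpha)$. By \eqref{e.crofton}, $\V(\alpha)\leq C\,\D(\alpha)$.

The next lemma computes $\ze^*\la$ by counting the cycles through a point. A \emph{smooth complete intersection} is a cycle cut out by forms whose differentials are independent at every point of their common zero set in $\CP^n$.

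\begin{lem}\label{l.count}
Let $\ze:X\to\cC_{\leq d}$ be a family.
\begin{itemize}
\item[(i)] The pull-back of $\ze^*\la$ to $X\times\R^n$ vanishes on $\{(x,y):y\notin|\ze(x)|\}$.
\item[(ii)] Let $X$ be a closed smooth $m$-manifold and let $y:X\to\R^n$ be smooth. Suppose that $y(x)\in|\ze(x)|$ only for $x=x_1,\dots,x_N$. Suppose also that, near each $x_l$, the cycle $\ze(x)$ is a smooth complete intersection whose affine equations $P_x:\R^n\to\R^m$ depend smoothly on $x$, and that $x\mapsto P_x(y(x))$ has invertible differential at $x_l$. Then $\langle\ze^*\la,[X]\rangle=N\bmod2$.
\end{itemize}
\end{lem}
\begin{proof}
Given a map $y:X\to\R^n$ and $r>0$, let $F_r(x)\in\cZ$ be obtained by applying the affine map $v\mapsto(v-y(x))/r$ to $\ze(x)$ and then applying $\rho$. By Lemma \ref{l.cont}, $F_r$ is continuous and homotopic to $\rho\circ\ze$. If $X$ is compact and $y(x)\notin|\ze(x)|$ for all $x$, then $F_r\equiv0$ for small $r$. Applying this to maps from finite complexes into the set in (i) proves (i).

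In (ii), there is a constant $L$ such that, for small $r$, $F_r(x)=0$ unless $x=x_l+rs$ with $|s|<L$ in local coordinates around some $x_l$. For such $x$, $F_r(x)$ is the zero set in $B$ of $v\mapsto r^{-1}P_x(y(x)+rv)$. As $r\to0$, this function of $(s,v)$ converges in $C^1$ to $As+A'v$, where $A$ is invertible and $A'$ is onto. So on the disc $|s|\leq L$ the map $F_r$ is homotopic, relative to the boundary, to a sweepout by parallel planes. Each $x_l$ therefore contributes $1$.
\end{proof}

\subsection{Joins}
Let $X$ be a finite simplicial complex whose vertices are colored with $N$ colors, and let $X_l$ be the subcomplex spanned by the vertices of color $l$. Then $X$ is a subcomplex of the join $X_1*\dots*X_N$. A point of $X$ can be written as $x=\sum_lt_lx_l$, with $t_l\geq0$, $\sum_lt_l=1$ and $x_l\in X_l$. Let $X^{[s]}$ be the subcomplex of points for which at most $s$ of the $t_l$ are non-zero.

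\begin{lem}\label{l.join}
If $\xi\in H^*(X)$ vanishes on $X^{[s]}$, then $\Sq_i\xi$ vanishes on $X^{[2s-i]}$. In particular, if $\xi$ vanishes on $X^{[i+1]}$ and $2^q\geq N$, then $\Sq_i^q\xi=0$.
\end{lem}
\begin{proof}
Identify $S^i$ with the unit sphere in the space of real polynomials of degree at most $i+1$ which have mean zero on $[0,1]$. Given $x=\sum t_lx_l$, divide $[0,1]$ into consecutive intervals $J_1,\dots,J_N$ of lengths $t_1,\dots,t_N$. The zeros of $\theta\in S^i$ are the moving interfaces. Keeping only the region where $\theta$ is positive, we define
\[
H(\theta,x)=\sum_lt_l(\theta)\,x_l,\qquad t_l(\theta)=\int_{J_l}\theta^+\Big/\int_0^1\theta^+ .
\]
The map $H:S^i\times X\to X$ is continuous, because $t_l(\theta)$ is bounded by a fixed multiple of $t_l$. The point $H(\theta,x)$ lies in the smallest simplex containing $x$, so $H$ is homotopic to the projection. Let $O$ be an open neighborhood of $X^{[s]}$ which deformation retracts to it. Then the pull-back of $\xi$ vanishes on $V=H^{-1}(O)$.

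If the color $l$ occurs in both $H(\theta,x)$ and $H(-\theta,x)$, then $\theta$ has a zero in the interior of $J_l$. There are at most $i+1$ such colors. So for $x\in X^{[2s-i]}$, the numbers of colors in $H(\theta,x)$ and $H(-\theta,x)$ add up to at most $2s+1$. One of these two points therefore lies in $X^{[s]}$, and Lemma \ref{l.guth} gives the first statement. By iteration, $\Sq_i^q\xi$ vanishes on $X^{[i+2^q]}$, which gives the second.
\end{proof}

If $E$ is a closed subset of a vector space $Y$, then the complement of $E\times E$ in $Y\times Y$ is homotopy equivalent to the join of two copies of $Y\setminus E$. This suggests a version of Lemma \ref{l.join} in which codimension replaces the number of colors. We use the basic properties of semi-algebraic sets from \cite{BCR98}.

Let $\pi:G\to G'$ be a continuous map between compact semi-algebraic sets, and let $\Delta\subset G'$ be closed and semi-algebraic. We say that $\xi\in H^*(G)$ has \emph{depth at least $s$ over $\Delta$} if there are a finite-dimensional real vector space $Y$ and a closed semi-algebraic set $E\subset\Delta\times Y$ such that
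\begin{itemize}
\item each fiber $E_t$, $t\in\Delta$, has codimension at least $s$ in $Y$;
\item the pull-back of $\xi$ to $G\times Y$ vanishes on $\{(g,y):(\pi(g),y)\notin E\}$.
\end{itemize}

\begin{lem}\label{l.depth}
Suppose that $\xi$ has depth at least $s$ over $\Delta$.
\begin{itemize}
\item[(i)] $\Sq_i\xi$ has depth at least $\max\{s,2s-i\}$ over $\Delta$.
\item[(ii)] If $\xi'$ has depth at least $s'$ over $\Delta'$, then $\xi\xi'$ has depth at least $s+s'$ over $\Delta\cap\Delta'$.
\item[(iii)] If $s>\dim\Delta$, then $\xi=0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) The same $Y$ and $E$ show that the depth is at least $s$. Let $\tilde Y$ be the vector space of affine maps $\phi:\R^{i+1}\to Y$, and put
\[
\tilde E=\{(t,\phi)\in\Delta\times\tilde Y:\phi(\theta)\in E_t\text{ and }\phi(-\theta)\in E_t\text{ for some }\theta\in S^i\}.
\]
This set is closed and semi-algebraic. For fixed $\theta$, the linear map $\phi\mapsto(\phi(\theta),\phi(-\theta))$ is onto $Y\times Y$. So each fiber $\tilde E_t$ has codimension at least $2s-i$. The pull-back of $\xi$ vanishes on the open set $V=\{(\theta,g,\phi):(\pi(g),\phi(\theta))\notin E\}$. By Lemma \ref{l.guth} with $X=G\times\tilde Y$, the pull-back of $\Sq_i\xi$ vanishes on $\{(g,\phi):(\pi(g),\phi)\notin\tilde E\}$.

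(ii) Use the space $Y\times Y'$ and the set whose fibers are $E_t\times E'_t$.

(iii) We have $\dim E<\dim Y$, so some $y\in Y$ lies in none of the $E_t$. Then $\xi$ vanishes on $G\times\{y\}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

The proof has four parts. In the first three we fix a tower $I=(q_0,\dots,q_{m-1})$ and write $N_j=N_j(I)$ and $\ell_j=\ell_j(I)$, with $\ell_{-1}=0$.

\textbf{Part 1.} We construct a family of algebraic cycles of degree at most $Cw(I)$. Put $e_{-1}=1$ and
\[
e_j=2^{\lceil q_j/(n-j)\rceil}e_{j-1},\qquad d_j=ne_j\qquad(0\leq j\leq m-1).
\]
Then $d_0\leq\dots\leq d_{m-1}$, and
\begin{equation}\label{e.degree}
d_0\cdots d_{m-1}=n^m\prod_j2^{(m-j)\lceil q_j/(n-j)\rceil}\leq Cw(I).
\end{equation}
By Bertini's theorem, there are real forms $P_0^\circ,\dots,P_{m-1}^\circ$ in $n+1$ variables, of degrees $d_0,\dots,d_{m-1}$, such that $P^\circ_0,\dots,P^\circ_j$ define a smooth complete intersection for every $j$.

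The quotient of the polynomial ring by $(P_0^\circ,\dots,P^\circ_{j-1})$ has Hilbert series
\[
(1-\tau)^{-(n+1-j)}\prod_{l<j}(1+\tau+\dots+\tau^{d_l-1}).
\]
So its dimension in degree $d_j$ is the number of tuples $(\nu_0,\dots,\nu_{n-1})$ of non-negative integers with $\sum\nu_l\leq d_j$ and $\nu_l<d_l$ for $l<j$. These include all the tuples with $\nu_l\leq e_l$ for $l<j$ and $\nu_l\leq e_j$ for $l\geq j$. Hence the dimension is greater than
\[
e_0\cdots e_{j-1}\,e_j^{\,n-j}=\prod_{l\leq j}(e_l/e_{l-1})^{n-l}\geq N_j .
\]
We can therefore choose a space $V_j$ of real forms of degree $d_j$, with $\dim V_j=N_j+1$, which contains $P_j^\circ$ and meets the ideal $(P_0^\circ,\dots,P^\circ_{j-1})$ only in $0$.

We now define smooth projective varieties $\bG_j$ over $\R$, together with morphisms $\ze_j$ from $\bG_j$ to the Chow variety of cycles of codimension $j+1$ and degree $d_0\cdots d_j$. The variety $\bG_j$ will be birational over $\PP(V_0)\times\dots\times\PP(V_j)$, so each of its points determines forms $P_0,\dots,P_j$ up to scale.

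Let $\bG_{-1}$ be a point and $\ze_{-1}=\CP^n$. Given $\bG_{j-1}$, the intersection cycle of $P_0,\dots,P_j$ defines a rational map from $\bG_{j-1}\times\PP(V_j)$ to the Chow variety. It is regular wherever the intersection is proper. By Hironaka's theorem \cite{Hir64}, there are a smooth projective variety $\bG_j$ over $\R$ and a birational morphism
\begin{equation}\label{e.blow}
\bG_j\to\bG_{j-1}\times\PP(V_j),
\end{equation}
which is an isomorphism over the set of proper intersections, such that the rational map lifts to a morphism $\ze_j$ on $\bG_j$.

Let $G_j$ be the set of real points of $\bG_j$. It is a closed smooth manifold of dimension $\ell_j$, and $\ze_j$ restricts to a family of real algebraic cycles on it. The real points of a proper Zariski closed subset of $\bG_j$ have dimension less than $\ell_j$. In particular, on real points \eqref{e.blow} is a diffeomorphism over a dense open set, so it preserves the mod $2$ fundamental class. Let $\pi_j:G_j\to G_{j-1}$ be the projection. By continuity,
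\begin{equation}\label{e.nested}
|\ze_j(g)|\subset|\ze_{j-1}(\pi_j(g))|\qquad\text{for all }g\in G_j.
\end{equation}

Call a point of $G_j$ \emph{good} if $P_0,\dots,P_j$ define a smooth complete intersection. The other points lie in a proper Zariski closed subset. Let $\Delta_{j-1}\subset G_{j-1}$ be the set of points which are not good, or for which the ideal $(P_0,\dots,P_{j-1})$ contains a non-zero element of $V_j$. The Hilbert function is constant on the good set. So $\Delta_{j-1}$ is Zariski closed, and it does not contain the point given by the forms $P^\circ_l$. Hence
\begin{equation}\label{e.dimDelta}
\dim\Delta_{j-1}<\ell_{j-1}\qquad(\text{with }\Delta_{-1}=\emptyset).
\end{equation}
A smooth complete intersection of positive dimension is irreducible, and its defining forms generate a prime ideal. So over $G_{j-1}\setminus\Delta_{j-1}$ every $P_j\in\PP(V_j)$ meets $\ze_{j-1}$ properly, and \eqref{e.blow} is an isomorphism there.

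\textbf{Part 2.} Let $a_j\in H^{j+1}(G_j)$ be the pull-back, under $\ze_j$, of the fundamental class of the space of cycles of codimension $j+1$, and let $a_{-1}=1$. Let $u_j\in H^1(G_j)$ be the pull-back of the hyperplane class of $\PP(V_j)$. We also write $a_{j-1}$ for $\pi_j^*a_{j-1}$, and we define the error term
\[
\eta_j=a_j+a_{j-1}u_j\in H^{j+1}(G_j).
\]

\begin{clm}\label{c.error}
$\eta_j$ has depth at least $j$ over $\Delta_{j-1}$.
\end{clm}
\begin{proof}
Take $Y=\R^n$ and
\[
E=\{(t,y)\in\Delta_{j-1}\times\R^n:y\in|\ze_{j-1}(t)|\}.
\]
This set is closed and semi-algebraic, and its fibers have dimension at most $n-j$. We must show that $\eta_j$ vanishes on $O=\{(g,y)\in G_j\times\R^n:(\pi_j(g),y)\notin E\}$. Mod $2$ homology classes are represented by closed manifolds \cite{Tho54}. So it suffices to evaluate $\eta_j$ on a smooth map $(g,y):\Sigma\to O$, where $\Sigma$ is a closed $(j+1)$-manifold, and we may perturb this map.

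Consider the incidence sets
\[
\mathcal I'=\{(g,y)\in O:y\in|\ze_{j-1}(\pi_j(g))|\},\qquad\mathcal I=\{(g,y)\in O:y\in|\ze_j(g)|\}.
\]
By \eqref{e.nested}, $\mathcal I\subset\mathcal I'$. By the definition of $O$, the set $\mathcal I'$ lies over $G_{j-1}\setminus\Delta_{j-1}$. It is therefore a closed submanifold of $O$ of codimension $j$, with regular equations $P_0(y)=\dots=P_{j-1}(y)=0$. Inside $\mathcal I'$, the set $\mathcal I$ is given by $P_j(y)=0$. The part of $\mathcal I$ where $g$ is not good has codimension at least $j+2$ in $O$. The remaining part is a submanifold of codimension $j+1$. After a perturbation, $\Sigma$ is transverse to $\mathcal I'$, misses the first part of $\mathcal I$, and is transverse to the second.

Let $\Gamma\subset\Sigma$ be the preimage of $\mathcal I'$, a closed $1$-manifold. If $j\geq1$, apply Lemma \ref{l.count}(ii) in codimension $j$ to maps from closed $j$-manifolds to $\Sigma$ which are transverse to $\Gamma$. It shows that $\Gamma$ is Poincar\'e dual to $g^*a_{j-1}$. For $j=0$ this is also true, since $\Gamma=\Sigma$. By Lemma \ref{l.count}(ii) in codimension $j+1$, $\langle g^*a_j,[\Sigma]\rangle$ is the number of zeros of $P_j(y)$ on $\Gamma$, modulo $2$. On $\Gamma$, $P_j(y)$ is a transverse section of the pull-back of the hyperplane bundle of $\PP(V_j)$. Hence
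\[
\langle g^*a_j,[\Sigma]\rangle=\langle g^*u_j,[\Gamma]\rangle=\langle g^*(a_{j-1}u_j),[\Sigma]\rangle .\qedhere
\]
\end{proof}

\textbf{Part 3.} Let $h_I\in H_*(\cZ)$ be the image of $[G_{m-1}]$ under $\rho\circ\ze_{m-1}$. We evaluate the classes $\la_T$ on $h_I$.

\begin{clm}\label{c.diag}
$\langle\la_I,h_I\rangle=1$.
\end{clm}
\begin{proof}
Let $\Theta_j=\Sq_0^{q_0}\cdots\Sq_j^{q_j}$, and let $\Theta_{-1}$ be the identity. By \eqref{e.rec}, $\Theta_j(a_j)$ has degree $\ell_j$. We show by induction that $\langle\Theta_j(a_j),[G_j]\rangle=1$. The case $j=-1$ is trivial and the case $j=m-1$ is the claim.

By Claim \ref{c.error} and Lemma \ref{l.depth}(i), $\Sq_j^{q_j}\eta_j$ has depth at least $j$ over $\Delta_{j-1}$. By Lemma \ref{l.depth}(i) and \eqref{e.rec}, $\Theta_j(\eta_j)$ then has depth at least $\ell_{j-1}$. So $\Theta_j(\eta_j)=0$, by \eqref{e.dimDelta} and Lemma \ref{l.depth}(iii). Since $\Theta_j$ is additive,
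\[
\Theta_j(a_j)=\Theta_j(a_{j-1}u_j).
\]
For a class $\xi$ pulled back from $G_{j-1}$, the Cartan formula reads
\[
\Sq_i(\xi u_j^r)=\Sq_i(\xi)\,u_j^{2r}+\sum_{l\geq1}\binom rl\Sq_{i-l}(\xi)\,u_j^{2r-l}.
\]
In each term of the last sum, the factor from $G_{j-1}$ has degree greater than $2\deg\xi-i$. We apply this formula repeatedly and note that $\Sq_ja_{j-1}=a_{j-1}$, because $a_{j-1}$ has degree $j$. We find that $\Theta_j(a_{j-1}u_j)$ equals $\Theta_{j-1}(a_{j-1})u_j^{N_j}$ plus terms whose factor from $G_{j-1}$ has degree greater than $\ell_{j-1}=\dim G_{j-1}$. These terms are zero. As \eqref{e.blow} preserves the fundamental class,
\[
\langle\Theta_j(a_j),[G_j]\rangle=\langle\Theta_{j-1}(a_{j-1}),[G_{j-1}]\rangle\cdot\langle u_j^{N_j},[\mathbb{RP}^{N_j}]\rangle=1.\qedhere
\]
\end{proof}

\begin{clm}\label{c.tri}
If $\langle\la_T,h_I\rangle\neq0$, then $\ell_j(T)\leq\ell_j(I)$ for every $j$.
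\end{clm}
\begin{proof}
Consider the projection $G_{m-1}\to G_j$ and the set $E=\{(t,y)\in G_j\times\R^n:y\in|\ze_j(t)|\}$. By \eqref{e.nested} and Lemma \ref{l.count}(i), the class $\ze_{m-1}^*\la$ has depth at least $j+1$ over $G_j$. By Lemma \ref{l.depth}(i), the operations $\Sq_i$ with $i>j$ preserve this bound. Together with \eqref{e.rec}, the same lemma then shows that $\ze^*_{m-1}\la_J$ has depth at least $\ell_j(J)$, for every tower $J$. By Lemma \ref{l.depth}(ii), $\ze^*_{m-1}\la_T$ has depth at least $\ell_j(T)$. By Lemma \ref{l.depth}(iii), it is zero if $\ell_j(T)>\dim G_j=\ell_j(I)$.
\end{proof}

\textbf{Part 4.} We now let the tower vary. For towers $J_1,\dots,J_r$, the Pontryagin product $h_{J_1}\cdots h_{J_r}$ is carried by the sum of the corresponding families, parametrized by the product of their parameter spaces. By \eqref{e.degree}, the cycles in this family have degree at most $C\sum_lw(J_l)$. For a finite set $S$ of towers, put $h_S=\prod_{I\in S}h_I$.

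\begin{clm}\label{c.span}
For every $S$, the class $\la_S^*$ is a sum of products $h_{J_1}\cdots h_{J_r}$ with $\sum_lw(J_l)\leq Cw(S)$.
\end{clm}
\begin{proof}
Since $\la_S^*=\prod_{I\in S}\la^*_{\{I\}}$, it suffices to treat $\la^*_{\{I\}}$ for a single tower $I$. We compare the vectors $\ell(\cdot)$ coordinatewise.

Let $S'$ and $T$ be finite sets of towers with $\langle\la_T,h_{S'}\rangle\neq0$. By \eqref{e.pont} and Claim \ref{c.tri}, there is a decomposition $T=\bigsqcup_{J\in S'}T_J$ with $\ell(T_J)\leq\ell(J)$ for all $J$. Hence $\ell(T)\leq\ell(S')$. If equality holds, then $\ell(T_J)=\ell(J)$ for all $J$. In that case every $T_J$ is non-empty, and $T_J=\{J\}$ whenever $T_J$ has one element. So either $|T|>|S'|$ or $T=S'$. The same argument and Claim \ref{c.diag} give $\langle\la_{S'},h_{S'}\rangle=1$.

Let $\mathcal S$ be the finite collection of sets $S'$ with $\ell(S')\leq\ell(I)$. We have shown that the classes $h_{S'}$, $S'\in\mathcal S$, lie in the span of $\{\la_T^*:T\in\mathcal S\}$. We have also shown that their matrix of coefficients is triangular, with ones on the diagonal, for a suitable ordering of $\mathcal S$. Hence $\la^*_{\{I\}}$ is a sum of classes $h_{S'}$ with $S'\in\mathcal S$. If $J\in S'\in\mathcal S$, then $N_j(J)\leq\ell_j(I)\leq mN_j(I)$ for all $j$. So $w(S')\leq Cw(I)$ by \eqref{e.geom}.
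\end{proof}

Let $\la_S$ be a monomial of $\alpha$ with $w(S)=w(\alpha)$. Then $\langle\alpha,\la_S^*\rangle=1$, so $\alpha$ is non-zero on one of the products in Claim \ref{c.span}. The family which carries that product detects $\alpha$ and has degree at most $Cw(\alpha)$. It is parametrized by the real points of a product of varieties $\bG_{m-1}$, and its general member is a sum of smooth complete intersections. This proves Theorem \ref{thm1}.\qed

\begin{rmk}
For cup powers the construction gives an explicit bound:
\[
\D(\la^p)\leq d^{\,m}\qquad\text{whenever}\qquad 1\leq p\leq\binom{n+d}{n}-m .
\]
To see this, take $d_j=d$ and $N_j=p$ for all $j$. The quotient ring in Part 1 has dimension $\binom{n+d}{n}-j\geq p+1$ in degree $d$, so the spaces $V_j$ exist. The class $a_{j-1}u_j$ has depth at least $j$ over $G_{j-1}$. Hence each term in the expansion of $a_j^p=(a_{j-1}u_j+\eta_j)^p$ which involves $\eta_j$ has depth at least $jp>\dim\Delta_{j-1}$ over $\Delta_{j-1}$, and is zero. By induction, $\langle a_j^p,[G_j]\rangle=1$. For $m=1$ this is the classical bound recalled in the introduction.
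\end{rmk}

\section{Proof of Theorem \ref{thm2}}\label{s.vol}

We will prove the following.

\begin{pro}\label{p.lower}
Let $S$ be a finite non-empty set of towers. Every family which detects $\la_S$ contains a cycle of mass at least $c\,w(S)$.
\end{pro}

A family which detects $\alpha$ detects one of the monomials of $\alpha$. So Proposition \ref{p.lower}, \eqref{e.crofton} and Theorem \ref{thm1} give
\[
c\,w(\alpha)\leq\V(\alpha)\leq C\,\D(\alpha)\leq C\,w(\alpha).
\]
The binary expansion of $p$ shows that $w(\la^p)$ is comparable to $p^{m/n}$. Thus Theorem \ref{thm2} follows from the proposition, whose proof has four parts. We write $Q=[0,1]^n$.

\textbf{Part 1.} We first show that an $i$-dimensional complex can be mapped so as to avoid prescribed sets of small $(n-i)$-dimensional content.

\begin{clm}\label{c.avoid}
There is $\ve=\ve(n)\in(0,1)$ with the following property. Let $0\leq i\leq n-1$ and let $K$ be a finite simplicial complex of dimension at most $i$. For each vertex $v$, let $E_v\subset Q$ be a finite union of closed cubes whose side lengths $s_l$ satisfy $\sum s_l^{\,n-i}<\ve$. Put $E_\tau=\bigcap_{v\in\tau}E_v$. Then there is a continuous map $\psi:K\to Q$ which sends the interior of each simplex $\tau$ into $Q\setminus E_\tau$.
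\end{clm}
\begin{proof}
Let $y_0,\dots,y_i$ be independent uniform random points of $Q$. Their convex hull meets a given cube of side $s\leq1$ with probability at most $Cs^{n-i}$. Indeed, the standard $i$-simplex has an $s$-net with at most $Cs^{-i}$ points $(t_l)$. For each of them, $\sum t_ly_l$ has density at most $(i+1)^n$, so it lies within $Cs$ of the cube with probability at most $Cs^n$.

Let $p_\tau(y_0,\dots,y_{l-1})$ be the probability that the convex hull meets $E_\tau$, when the first $l$ points are fixed and the others are random. With no point fixed, $p_\tau\leq C_0\ve$ for some $C_0=C_0(n)$. Also $p_\tau\leq p_{\tau'}$ if $\tau'\subset\tau$. Let $L=L(n)$ be larger than the number of chains of proper faces of an $(n-1)$-simplex, including the empty chain. We choose points $y_\tau\in Q$, in order of increasing $\dim\tau$, such that
\begin{equation}\label{e.markov}
p_{\tau_l}(y_{\tau_0},\dots,y_{\tau_l})\leq L^{l+1}C_0\ve\qquad\text{for every chain }\tau_0\subsetneq\dots\subsetneq\tau_l .
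\end{equation}
This is possible for the following reason. For a chain ending in $\tau$, the average of the left side over $y_\tau$ is $p_\tau(y_{\tau_0},\dots,y_{\tau_{l-1}})\leq L^lC_0\ve$. By Markov's inequality, the chain excludes a set of points $y_\tau$ of measure at most $1/L$. There are fewer than $L$ such chains.

Choose $\ve$ with $L^nC_0\ve<1$. Then the probability in \eqref{e.markov} is less than $1$, so the convex hull of $y_{\tau_0},\dots,y_{\tau_l}$ misses $E_{\tau_l}$. Let $\psi$ be the map which is affine on the barycentric subdivision and sends the barycenter of $\tau$ to $y_\tau$.
\end{proof}

\textbf{Part 2.} The next claim lets us pass through many Steenrod squares at the cost of a single constant.

\begin{clm}\label{c.step}
Let $\xi\in H^*(\cZ)$ vanish on an open set $U$. Let $0\leq i\leq m$, let $R\geq1$ be a power of $2$, and let $2^q\geq R^{n-i}$. Then $\Sq_i^q\xi$ vanishes on an open set $U'\subset\cZ$ with the following property. For every $z\notin U'$ there is a collection $\cB$ of balls of radius $1/R$ in $B$ such that
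\begin{itemize}
\item[(a)] $z_\beta\notin U$ for all $\beta\in\cB$;
\item[(b)] $\ve R^{n-i}\leq|\cB|\leq R^{n-i}$;
\item[(c)] every ball of radius $s\geq1/R$ meets at most $C(sR)^{n-i}$ members of $\cB$.
\end{itemize}
\end{clm}
\begin{proof}
If $R=1$, take $U'=U$ and $\cB=\{B\}$. Let $R\geq2$. For $y\in Q$, let $\beta_y\subset B$ be the ball with center $y/(2\sqrt n)$ and radius $1/R$. Divide $Q$ into $R^n$ closed \emph{cells} of side $1/R$. For a dyadic cube $D\subset Q$ of side $s\geq1/R$, put $\capa(D)=(sR)^{n-i}$.

Given a set $A$ of cells, we define integers $\mu_A(D)$ recursively. If $D$ is a cell, $\mu_A(D)$ is $1$ when $D\in A$ and $0$ otherwise. For larger $D$,
\[
\mu_A(D)=\min\Big\{\capa(D),\ \sum_{D'\text{ child of }D}\mu_A(D')\Big\}.
\]
Put $\mu(A)=\mu_A(Q)$. Call $D$ \emph{full} if $\mu_A(D)=\capa(D)$, and let $\hat A\subset Q$ be the union of the full cubes. Then:
\begin{itemize}
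\item[(1)] $\hat A$ contains the cells of $A$, and both $\hat A$ and $\mu(A)$ are monotone in $A$.
\item[(2)] $\mu(A)$ is the sum of $\capa(D)$ over the maximal full cubes $D$.
\item[(3)] If $A\subset A'$ and $\mu(A)=\mu(A')$, then $\hat A=\hat A'$.
\item[(4)] $A$ has a subset consisting of $\mu(A)$ cells, at most $\capa(D)$ of which lie in each $D$.
\end{itemize}
Properties (1) and (2) follow at once from the recursion. For (3), a cube which is not full for $A'$ is not full for $A$. So $\mu(A)=\sum\mu_A(D)$, summed over the maximal full cubes of $A'$. This equals $\mu(A')$ only if all these cubes are full for $A$. For (4), go up through the dyadic cubes and discard cells whenever a capacity is exceeded.

For $z\in\cZ$, let $A(z)$ be the set of cells which contain a point $y$ with $z_{\beta_y}\notin U$. Since cells are compact, $A(z')\subset A(z)$ for all $z'$ near $z$. So
\[
U'=\{z:\mu(A(z))<\ve R^{n-i}\}
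\]
is open. If $z\notin U'$, apply (4) to $A(z)$ and pick one point $y$ with $z_{\beta_y}\notin U$ in each selected cell. The balls $\beta_y$ satisfy (a), (b) and (c).

It remains to show that $\Sq_i^qF^*\xi=0$ for every family $F:X\to U'$. After subdividing $X$, we can assign to each vertex $v$ a set $A_v$ of cells such that $\mu(A_v)<\ve R^{n-i}$ and $A(F(x))\subset A_v$ for all $x$ in the closed star of $v$. For a simplex $\sigma$, put $A_\sigma=\bigcap_{v\in\sigma}A_v$. Let $X'$ be the barycentric subdivision of $X$, and give the barycenter of $\sigma$ the color $\mu(A_\sigma)$. There are at most $R^{n-i}\leq2^q$ colors. By Lemma \ref{l.join}, it suffices to show that $F^*\xi$ vanishes on $(X')^{[i+1]}$.

Send the barycenter of $\sigma$ to $\hat A_\sigma$. This defines a simplicial map $\kappa$ from $(X')^{[i+1]}$ onto a finite complex $K$ whose vertices are subsets of $Q$. On a simplex of $X'$ the sets $A_\sigma$ are nested. So by (3), vertices of the same color in a simplex have the same image, and $\dim K\leq i$. By (2), Claim \ref{c.avoid} applies to $K$, with each vertex $\hat A_\sigma$ serving as its own set $E_v$. Let $\psi$ be the resulting map and put $y(x)=\psi(\kappa(x))$.

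Suppose that $x$ lies in the simplex of $X'$ given by a chain $\sigma_0\subset\dots\subset\sigma_l$. Then $x\in\sigma_l$, so $A(F(x))$ is contained in each of $A_{\sigma_0},\dots,A_{\sigma_l}$. Hence $y(x)$ lies in no cell of $A(F(x))$, which means that $F(x)_{\beta_{y(x)}}\in U$. By Section \ref{s.cycles}, the restriction of $F$ to $(X')^{[i+1]}$ is therefore homotopic to a map into $U$, and $F^*\xi$ vanishes there.
\end{proof}

\textbf{Part 3.} We apply Claim \ref{c.step} a bounded number of times to each tower in $S$. Let $h$ be a positive multiple of $3$, to be chosen later in terms of $n$. The constants in this part and in \eqref{e.overlap} do not depend on $h$.

To a tower $I$ we attach $v=(v_0,\dots,v_{m-1})\in h\Z^m$, defined by $v_{-1}=0$ and
\[
v_j-v_{j-1}=h\Big\lfloor\frac{q_j}{h(n-j)}\Big\rfloor .
\]
Let $v_m$ be a multiple of $3$, the same for all $I\in S$, which is larger than all the numbers $v_{m-1}$. Put $r=2^{-v_m}$ and
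\[
W(v)=2^{v_0+\dots+v_{m-1}},\qquad f_v(s)=ks+\sum_{j=0}^{m-1}\min\{v_j,s\}\quad(0\leq s\leq v_m).
\]
The function $f_v$ is concave. It has slope $n-j$ on $[v_{j-1},v_j]$ for $0\leq j\leq m$, and $2^{f_v(v_m)}=r^{-k}W(v)$. Divide each of these $m+1$ intervals into three equal parts. We call the resulting integers $0=s_0\leq s_1\leq\dots\leq s_{3m+3}=v_m$ the \emph{test scales} of $v$.

Start with $\xi=\la$ and $U=\{\cF<\delta\}$, as in \eqref{e.delta}. Apply Claim \ref{c.step} successively for $l=3m+3,\dots,1$, with $R=2^{s_l-s_{l-1}}$ and with $i=j$ when $3j<l\leq3j+3$. For $j=m$ we may use any number of squares, because $\Sq_m\la=\la$. For $j<m$ we have $q_j\geq(n-j)(v_j-v_{j-1})$, so the $q_j$ available squares can be shared among the three steps. We obtain an open set $U_I$ on which $\la_I$ vanishes.

If $z\notin U_I$, the claim produces a tree of nested balls with root $B$, in which the balls of generation $l$ have radius $2^{-s_l}$. Call the balls of the last generation \emph{leaves}, and count them with multiplicity. Then:
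\begin{itemize}
\item[(A)] each leaf $\beta$ has radius $r$, and $\|z\|(\beta)\geq\delta r^k$;
\item[(B)] generation $l$ has at most $2^{f_v(s_l)}$ balls, and there are at least $c\,2^{f_v(v_m)}$ leaves;
\item[(C)] for $0\leq s\leq v_m$, a ball of radius $2^{-s}$ meets at most $C2^{f_v(v_m)-f_v(s)}$ leaves.
\end{itemize}
Property (A) follows from (a) and $\cF\leq\bM$, and (B) follows from (b). For (C), let $s_{l-1}\leq s\leq s_l$. By (c), applied to each earlier generation, the given ball meets at most $C$ balls of generation $l-1$. By (c) again, it meets at most $C2^{f_v(s_l)-f_v(s)}$ children of each of them. By (b), each child has at most $2^{f_v(v_m)-f_v(s_l)}$ leaves below it.

\textbf{Part 4.} Finally, we show that the trees of different towers use essentially different parts of $z$. Choose $S'\subset S$ containing exactly one tower for each vector $v$ that occurs. The class $\la_S$ vanishes on $\bigcup_{I\in S'}U_I$. So a family which detects $\la_S$ contains a cycle $z$ outside this union. Fix such a $z$ and a tree for each $I\in S'$.

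Partition $\R^n$ into half-open cubes of side $r$. Let $\mathcal E_v$ be the set of cubes which contain the center of a leaf of the tree with vector $v$. By (A), and by (B) and (C) with $s=v_m$,
\begin{equation}\label{e.size}
\bM(z)\geq c\,r^k\Big|\bigcup_v\mathcal E_v\Big|,\qquad r^k|\mathcal E_v|\geq c_1W(v),
\end{equation}
where $c_1=c_1(n)>0$.

\begin{clm}\label{c.overlap}
For $v\neq v'$,
\begin{equation}\label{e.overlap}
r^k|\mathcal E_v\cap\mathcal E_{v'}|\leq C\,\max\{W(v),W(v')\}\,2^{-|v-v'|_\infty/6}.
\end{equation}
\end{clm}
\begin{proof}
Let $\varphi=f_{v'}-f_v$ and $\Lambda=\max|\varphi|$. For $0\leq j\leq m$ we have
\[
v_0+\dots+v_{j-1}=\max_{0\leq s\leq v_m}\big(f_v(s)-(n-j)s\big),
\]
and likewise for $v'$. Hence $|v-v'|_\infty\leq2\Lambda$.

After exchanging $v$ and $v'$ if necessary, $\varphi(s^*)=\Lambda$ at a point $s^*$ of some interval $[v_{j-1},v_j]$. On this interval $f_v$ is affine, so $\varphi$ is concave. Let $s$ be a trisection point of the interval nearest to $s^*$. Then $s=ts^*+(1-t)s'$, where $s'$ is an endpoint and $2/3\leq t\leq1$. So $s$ is a test scale of $v$, and
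\[
\varphi(s)\geq t\Lambda-(1-t)\Lambda\geq\Lambda/3\geq|v-v'|_\infty/6 .
\]
By (B), the cubes of $\mathcal E_v$ are covered by at most $C2^{f_v(s)}$ balls of radius $2^{-s}$. By (C), each of these balls meets at most $C2^{f_{v'}(v_m)-f_{v'}(s)}$ leaves of the tree of $v'$. Hence $|\mathcal E_v\cap\mathcal E_{v'}|\leq C\,r^{-k}W(v')\,2^{-\varphi(s)}$.
\end{proof}

The vectors $v$ are distinct points of $h\Z^m$. By \eqref{e.size}, \eqref{e.overlap} and the inclusion-exclusion inequality,
\[
r^k\Big|\bigcup_v\mathcal E_v\Big|\geq\Big(c_1-C\sum_{\nu\in h\Z^m\setminus\{0\}}2^{-|\nu|_\infty/6}\Big)\sum_vW(v).
\]
We now fix $h=h(n)$ so large that the factor in parentheses is at least $c_1/2$. At most $(hn)^m$ towers have the same vector $v$, and each of them satisfies $w(I)\leq2^{hm^2}W(v)$. Therefore
\[
\bM(z)\geq c\sum_vW(v)\geq c\,w(S).
\]
This proves Proposition \ref{p.lower} and Theorem \ref{thm2}.\qed

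\begin{proof}[Proof of Corollary \ref{cor}]
The classes $\la_S^*$ with $\deg\la_S=p$ form a basis of $H_p(\cZ)$. For such an $S$, every $J\in S$ has $N_j(J)\leq p$ for all $j$. So $w(S)\leq Cp^{m/n}$ by \eqref{e.geom}. By Claim \ref{c.span}, $\la_S^*$ comes from $H_p(\cC_{\leq d})$ as soon as $d\geq Cp^{m/n}$. This is the first statement. By Theorem \ref{thm2}, there is $q\leq Cd^{n/m}$ with $\D(\la^q)>d$. The non-zero class $\la^q$ then pulls back to zero on $\cC_{\leq d}$, so the map on homology is not onto for $p=mq$.
\end{proof}

\begin{thebibliography}{LMN18}

\bibitem[Alm62]{Alm62} F. Almgren, \emph{The homotopy groups of the integral cycle groups}, Topology \textbf{1} (1962), 257--299.

\bibitem[Ara57]{Ara57} S. Araki, \emph{Steenrod reduced powers in the spectral sequences associated with a fibering}, Mem. Fac. Sci. Kyusyu Univ. Ser. A \textbf{11} (1957).

\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

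\bibitem[BH61]{BH61} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France \textbf{89} (1961), 461--513.

\bibitem[CM23]{CM23} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 245--342.

\bibitem[Dey20]{Dey20} A. Dey, \emph{A sub-additive inequality for the volume spectrum}, arXiv preprint, 2020.

\bibitem[FF60]{FF60} H. Federer and W. Fleming, \emph{Normal and integral currents}, Ann. of Math. \textbf{72} (1960), 458--520.

\bibitem[GKZ94]{GKZ94} I. Gelfand, M. Kapranov and A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[GL25]{GL25} L. Guth and Y. Liokumovich, \emph{Parametric inequalities and Weyl law for the volume spectrum}, Geom. Topol. \textbf{29} (2025), 863--902.

\bibitem[Gro88]{Gro88} M. Gromov, \emph{Dimension, non-linear spectra and width}, Geometric aspects of functional analysis, Lecture Notes in Math. 1317, Springer, 1988, 132--184.

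\bibitem[Gro03]{Gro03} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. \textbf{13} (2003), 178--215.

\bibitem[Gro10]{Gro10} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. \textbf{20} (2010), 416--526.

\bibitem[Gut09]{Gut09} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009), 1917--1987; arXiv:math/0702066.

\bibitem[Hir64]{Hir64} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem[HR65]{HR65} C. Hobby and J. Rice, \emph{A moment problem in $L_1$ approximation}, Proc. Amer. Math. Soc. \textbf{16} (1965), 665--670.

\bibitem[IMN18]{IMN18} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018), 963--972.

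\bibitem[Lam90]{Lam90} T.-K. Lam, \emph{Spaces of real algebraic cycles and homotopy theory}, Ph.D. thesis, SUNY Stony Brook, 1990.

\bibitem[Law89]{Law89} H. B. Lawson, \emph{Algebraic cycles and homotopy theory}, Ann. of Math. \textbf{129} (1989), 253--291.

\bibitem[LMN18]{LMN18} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. \textbf{187} (2018), 933--961.

\bibitem[MN17]{MN17} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017), 577--616.

\bibitem[MP15]{MP15} J. Matou\v{s}ek and Z. Pat\'akov\'a, \emph{Multilevel polynomial partitions and simplified range searching}, Discrete Comput. Geom. \textbf{54} (2015), 22--41.

\bibitem[Ser53]{Ser53} J.-P. Serre, \emph{Cohomologie modulo $2$ des complexes d'Eilenberg--MacLane}, Comment. Math. Helv. \textbf{27} (1953), 198--232.

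\bibitem[Son23]{Son23} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023), 859--895.

\bibitem[Sta24]{Sta24} B. Staffa, \emph{Weyl law for $1$-cycles}, arXiv:2410.23192.

\bibitem[Ste47]{Ste47} N. Steenrod, \emph{Products of cocycles and extensions of mappings}, Ann. of Math. \textbf{48} (1947), 290--320.

\bibitem[Tho54]{Tho54} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954), 17--86.

\bibitem[Wu26]{Wu26} X. Wu, \emph{Weyl law for the $p$-width of $k$-cycles}, arXiv:2612.08553.

\end{thebibliography}

\end{document}
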